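\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Maximally Recoverable Codes with Locality\\ Require Stretched-Exponential Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a linear code with $k$ data symbols and $h$ heavy parities, in which each group of $r$ symbols is protected by one local parity. The code is maximally recoverable if it corrects every erasure pattern that this layout permits. The known general constructions use alphabets of size exponential in $\min\{r,h\}$, while the known lower bounds are at most quadratic in the code length. We prove that in every fixed characteristic, and in particular in characteristic two, the alphabet must have size $2^{\min\{r,h,k/r\}^{\Omega(1)}}$. For a wide range of parameters this determines the optimal number of bits per symbol up to a polynomial.
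\end{abstract}

\section{Introduction}

A code has locality $r$ if an erased symbol can be restored from $r$ other symbols. In storage systems this is achieved by splitting the symbols into groups of size $r$ and adding a local parity to each group. A further $h$ heavy parities, which depend on all $k$ data symbols, guard against larger failures. Gopalan, Huang, Jenkins and Yekhanin~\cite{GHJY} call such a code a {\it local} $(k,r,h)$-code if the heavy parities belong to the groups, and {\it data-local} if they do not.

The coefficients of the heavy parities determine which erasure patterns can be corrected. With the best choice the code corrects one erasure in every group together with any $h$ more. Such codes are called maximally recoverable (MR)~\cite{CHL}, or partial MDS~\cite{BHH}.

MDS codes exist over fields of linear size. The question raised in~\cite{GHJY} is how much larger the field has to be for MR codes. Even the existence of MR codes over fields whose size is a fixed polynomial in the length has been open~\cite{GHKSWY,BG}.

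\subsection{Our results and related work}

We show that polynomial size is far from enough. For every prime $p$ there is a constant $c>0$ such that an MR local or data-local $(k,r,h)$-code over a field $\F_q$ of characteristic $p$ satisfies
$$\log q\ \geq\ c\cdot\min\{r,\,h,\,k/r\}^{c}$$
(Theorem~\ref{Th:Main}). For example, when $r=h=\sqrt k$ the rate tends to one, but each symbol needs $k^{\Omega(1)}$ bits.

Let $n$ be the code length. The constructions of~\cite{GHJY} use $O(h\log n)$ bits per symbol. Constructions from skew polynomials~\cite{MK,GG,CMST} use $O(\min\{r,h\}\log n)$ bits. Both are available in characteristic two. Our bound shows that a polynomial dependence on $\min\{r,h\}$ is necessary.

The closest earlier lower bound is due to Gopi, Guruswami and Yekhanin~\cite{GGY}. It gives $q=\Omega(nr)$ for constant $h\geq3$ and at least $h$ groups. It is superpolynomial only if the number of local parities per group grows. Superpolynomial bounds were also known for grid and tensor topologies~\cite{GHKSWY,KLR,BDG}. Our theorem has two limitations. The exponent $c$ is very small and depends on $p$, and the bound says nothing new when $r$, $h$ or $k/r$ is constant.

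We now outline the proof. An MR code gives a family of point sets in $\F_q^h$, one per group, whose chords are in general position. We project along random chords to a space of small dimension, and study the entropy of the image of a window of points. Two inequalities drive the argument.
\begin{itemize}
\item Replacing one of the chords moves the image along a line. By the joints theorem, the average entropy of a point in the window is at least about the entropy of the direction of a new chord.
\item Given the window, new points are nearly independent. The direction of a new chord then has more entropy than a new point, by a constant factor, unless the distribution of points is nearly invariant under many homotheties. We show that such invariance leads to an uncorrectable pattern. The only exception is translation along one small subspace, the {\it core}, which we factor out.
\end{itemize}
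Hence the entropy per point decays polynomially with the size of the window. It starts at $\mathrm{poly}(\log q)$ and cannot drop below one. So the code has no room for a window larger than $\mathrm{poly}(\log q)$.

We use the entropic joints theorem of Chao and Yu~\cite{CY}, which builds on~\cite{GK,Zhang}. We also use the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT1,GGMT2}; this is the only place where the characteristic matters. Lemma~\ref{Lemma:Pin} is the standard pinning argument~\cite{Mon,RT}. Lemma~\ref{Lemma:Atoms} combines the random hyperplane of~\cite{GGY} with a planted second moment argument as in~\cite{MNSZ}. Proposition~\ref{Prop:Directions} is an entropic relative of theorems on sets that determine few directions~\cite{BBBSS}, and its proof uses the calculus of~\cite{Tao}.

\subsection{Organization}
Section~\ref{Sec:Prelim} translates MR codes into point configurations and states the results we cite. Section~\ref{Sec:Indep} proves three statements about independent random vectors. Section~\ref{Sec:Proj} introduces random projections and the core. Section~\ref{Sec:Lower} proves the lower bound, and Section~\ref{Sec:Asymp} compares it with the constructions. Section~\ref{Sec:Open} lists open questions.

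\section{Preliminaries}\label{Sec:Prelim}

Our conventions are as follows.
\begin{itemize}
\item $\F=\F_q$ has characteristic $p$, and implied constants depend only on $p$. Logarithms are binary, $[n]=\{1,\ldots,n\}$, and $\spn{\cdot}$ denotes linear span.
\item $H$ is Shannon entropy and $I$ is mutual information. {\it Submodularity} is the fact that $H(X,Y)+H(W)\leq H(X)+H(Y)$ whenever $W$ is both a function of $X$ and a function of $Y$.
\item Suppose $X$ takes at most $2^M$ values. If $Y$ determines $X$ outside an event of probability $\delta$, then $H(X\mid Y)\leq1+\delta M$ (Fano). Consequently, changing the law of $X$ by $\delta$ in total variation changes $H(X)$ by at most $1+\delta M$.
\item $\TC(X_1,\ldots,X_s\mid Q)=\sum_iH(X_i\mid Q)-H(X_1,\ldots,X_s\mid Q)$. By Pinsker's inequality, making the $X_i$ conditionally independent given $Q$ changes the joint law by at most $\sqrt{\TC}$ in total variation.
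\item Let $A=O+A_0$ be an affine subspace with direction space $A_0$. The {\it projection from $A$} is $\pi_A(y)=A_0+\spn{y-O}$. It does not depend on the choice of $O\in A$.
\item Let $Y$ have law $\nu$. For subspaces $E\subseteq E'$, $\err_\nu(E,E')$ is the least error probability of a rule that guesses $Y\bmod E$ from $Y\bmod E'$. Likewise $\err_\nu(A)$ is the least error probability in guessing $Y\bmod A_0$ from $\pi_A(Y)$.
\end{itemize}

\begin{definition}[\cite{GHJY}]
A local $(k,r,h)$-code extends $k$ data symbols by $h$ linear combinations of them, splits these $k+h$ symbols into groups of size $r$, and appends to each group a symbol that makes the group sum to zero. In a data-local code only the data symbols are grouped. Such a code is MR if every way of deleting one coordinate from each group leaves a $[k+h,k]$ MDS code.
\end{definition}

\begin{definition}
A $(g,r,h)$-configuration consists of $g$ groups of $r+1$ points in $\F^h$. A chord is a difference of two points of one group. The configuration is MR if, for every choice of a base point in each group, any $h$ or fewer chords that join points to their base points are linearly independent.
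\end{definition}

\begin{lemma}\label{Lemma:Config}
An MR local or data-local $(k,r,h)$-code yields an MR $(2\mu,\mu,\mu)$-configuration over the same field, where $\mu=\lfloor\frac12\min\{r,h,k/r\}\rfloor$.
\end{lemma}
\begin{proof}
Take a parity check matrix made of the local constraints and $h$ further rows. The columns of these $h$ rows are our points. Delete one base coordinate from each group, and eliminate it using the local constraint. The parity check columns of the resulting MDS code are the chords to the base points, together with the columns of the heavy parities in the data-local case. So any $h$ of them are independent.

Keep $2\mu\leq k/r$ groups, and $\mu+1$ points in each. At least $h$ columns of the MDS code lie outside these groups. Fix $h-\mu$ of them and pass to the quotient by their span.
\end{proof}

We need three known results. The first is the geometric Shearer inequality of~\cite{CY}, specialized to lines: take the complete $(s-1)$-uniform hypergraph on $s$ vertices, with distinct colors and weights $\frac1{s-1}$.

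\begin{theorem}[\cite{CY}]\label{Th:Joints}
Let $\mathbb L$ be a finite field and $s\geq2$. Let $P$ be a random point of $\mathbb L^s$, and let $\Lambda_1,\ldots,\Lambda_s$ be random lines through $P$ whose directions are always linearly independent. Then $\sum_iH(P\mid\Lambda_i)\leq H(P)+\log s!$.
\end{theorem}

For independent $X,X'$ in an abelian group put $\dist(X,X')=H(X-X')-\frac12H(X)-\frac12H(X')$.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT2}}]\label{Th:PFR}
Let $X,X'$ take values in a finite abelian group of exponent $p$, and let $\delta=\dist(X,X')$. There is a subgroup $K$ whose uniform distribution $U_K$ has $\dist(X,U_K)=O(\delta)$ and $\dist(X',U_K)=O(\delta)$.
\end{theorem}

We have $H(X-U_K)=\log|K|+H(X\bmod K)\geq\max\{H(X),\log|K|\}$. Hence this subgroup satisfies $\log|K|\leq H(X)+O(\delta)$, and both $H(X\bmod K)$ and $H(X'\bmod K)$ are $O(\delta)$.

A family $\mathcal F\subseteq\{0,1\}^s$ {\it shatters} a set of coordinates if every $0/1$ pattern on that set extends to a member of $\mathcal F$.

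\begin{lemma}[\cite{Pajor}]\label{Lemma:Pajor}
A family $\mathcal F$ shatters at least $|\mathcal F|$ sets.
\end{lemma}

Throughout the proof $\ell=\lceil\log q\rceil$ is assumed to be sufficiently large, and
$$d=\ell^4,\qquad n_0=3d^2\ell,\qquad D=dn_0,\qquad J=\ell^{20},\qquad m=J^{20}.$$
The letter $j$ denotes an integer in $[J,2J]$.

\section{Independent random vectors}\label{Sec:Indep}

In this section we give two ways in which independent random vectors produce a linear dependency. We then bound the entropy of the direction between two independent points.

\subsection{Small atoms}

\begin{lemma}\label{Lemma:Atoms}
Let $\nu$ be a distribution on $\F^j$ in which every point has mass at most $\alpha=J^42^{-\ell^3}$. With probability at least $1/(32j)$, some $j$ out of $2j^2$ independent samples from $\nu$ are linearly dependent.
\end{lemma}
\begin{proof}
Call $x\in\F^j$ good if $|q\,\nu(x^\perp)-1|\leq1/j$. For a uniform $x$, the mean of $(\nu(x^\perp)-1/q)^2$ is at most the probability that two samples are linearly dependent, which is at most $2q\alpha$. So at least half of all $x$ are good.

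In the {\it planted} distribution we pick a uniform good $x$, and then draw $Y_1,\ldots,Y_j$ independently from $\nu$ conditioned on $x^\perp$. These vectors are linearly dependent. The probability that some $\ell$ of them are dependent is at most $j^\ell q^\ell\cdot2q\alpha\leq\frac12$. Let $\mathcal C_s$ be the set of $s$-tuples of rank $s-1$ in which any $\ell$ or fewer members are independent. For some $s\leq j$ the planted tuple $(Y_1,\ldots,Y_s)$ lies in $\mathcal C_s$ with probability $\bar w\geq1/(2j)$.

Let $w$ be the density of the planted $s$-tuple with respect to $\nu^s$, multiplied by the indicator of $\mathcal C_s$. From now on expectations refer to independent samples from $\nu$, so $\E w=\bar w$. For $\mathcal I\subseteq[s]$, the quantity $\E[w\mid Y_{\mathcal I}]$ is at most the planted density of $Y_{\mathcal I}$, which is at most
$$2q^{-\mathrm{rank}\,Y_{\mathcal I}}\left(\frac q{1-1/j}\right)^{|\mathcal I|}\leq8q^{|\mathcal I|-\mathrm{rank}\,Y_{\mathcal I}}.$$
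It also vanishes unless $Y_{\mathcal I}$ extends to a member of $\mathcal C_s$. So it is at most $8$ when $|\mathcal I|\leq\ell$, and at most $8q$ always.

Let $X$ be the average of $w$ over all increasing $s$-tuples of the $2j^2$ samples. Two random tuples share more than $\ell$ samples with probability at most $2^{-\ell}\leq1/q$. Hence $\E X^2\leq16\bar w$, and $\Pr[X>0]\geq\bar w^2/\E X^2\geq1/(32j)$.
\end{proof}

\subsection{Confined moves}

In the next lemma each vector $u$ may be moved to $u+\kappa$, and the moves $\kappa$ are confined to a slowly growing chain of subspaces.

\begin{lemma}\label{Lemma:Moves}
Let $0=E_0\subsetneq E_1\subsetneq\dots\subsetneq E_{n_0}\subsetneq\F^j$ be subspaces with $\dim E_i/E_{i-1}\leq d$. For each $i\in[n_0]$ suppose we have a distribution of pairs of vectors $(u,\kappa)$ such that
\begin{itemize}
\item $\Pr[\kappa\in E_i\setminus E]\geq J^{-5}$ for every subspace $E$ with $E_{i-1}\subseteq E\subsetneq E_i$;
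\item $\Pr[u\in E]\leq J^{-7}$ for every proper subspace $E$ of $\F^j$.
\end{itemize}
Draw $J^8$ pairs from each distribution, all independently. With probability at least $0.9$ there are $j$ drawn pairs $(u_a,\kappa_a)$ and bits $b_a\in\{0,1\}$ for which the vectors $u_a+b_a\kappa_a$ are linearly dependent.
\end{lemma}
\begin{proof}
We select pairs one at a time. From the $i$-th distribution we select a set $\Omega_i$ made of $3d\ell$ batches. In each batch the moves $\kappa_a$ lie in $E_i$ and form a basis of $E_i/E_{i-1}$. Thus $|\Omega_i|\leq n_0$. Since $n_0^2\leq j$, we can then select further pairs from the last distribution, to have $j$ pairs in all.

We also require each new $u$ to avoid the following subspaces, whenever they are proper: the span of the earlier $u_a$, and for each $i$ the sum of $E_{n_0}$ and the span of the earlier $u_a$ with $a\notin\Omega_i$. A new sample is acceptable with probability at least $J^{-5}-(n_0+1)J^{-7}\geq J^{-5}/2$. The expected number of samples we examine is at most $4J^6$, so the selection succeeds with probability at least $0.9$.

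The selected $u_a$ form a basis. Since $\dim E_{n_0}\geq n_0\geq|\Omega_i|$, we also have $E_{n_0}+\spn{u_a:a\notin\Omega_i}=\F^j$ for every $i$. Pick a uniform $x\in E_{n_0}$ and write $x=\sum_a\lambda_au_a$. Then for each $i$ the vector $(\lambda_a)_{a\in\Omega_i}$ is uniform. So the sums $\sum\lambda_a\kappa_a$ over the batches of $\Omega_i$ are $3d\ell$ independent uniform elements of $E_i/E_{i-1}$, a group of order at most $2^{d\ell}$.

The nonempty subset sums of these elements are uniform and pairwise independent. By Chebyshev's inequality and a union bound, they cover the group except with probability $2^{2d\ell}/(2^{3d\ell}-1)<1/n_0$ (this argument goes back to~\cite{ER}). Fix an $x$ for which they cover the group for every $i$. In particular $\lambda\neq0$.

Going from $i=n_0$ down to $i=1$, choose the bits on $\Omega_i$ so that $x+\sum b_a\lambda_a\kappa_a$, summed over the bits chosen so far, lies in $E_{i-1}$. Set the remaining bits to zero. Then $\sum_a\lambda_a(u_a+b_a\kappa_a)=0$.
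\end{proof}

\subsection{Directions}

\begin{proposition}\label{Prop:Directions}
There are constants $c_0\in(0,1]$ and $C_0$, depending only on $p$, with the following property. Let $Y,Y'$ be independent samples from a distribution $\nu$ on a finite $\F$-vector space. Suppose that, for some $M\geq1$:
\begin{itemize}
\item $\nu$ is supported on at most $2^M$ points, and every affine line has mass at most $\beta/M$;
\item $H(Y\mid Y\bmod E)\leq\theta$ for every subspace $E$ of dimension at most $C_0M$;
\item $H(Y\mid\pi_A(Y))\leq\theta$ for every affine subspace $A$ of dimension at most one.
\end{itemize}
Then $H(\spn{Y-Y'})\geq(1+c_0)H(Y)-O(\theta+\beta+1)$.
\end{proposition}
\begin{proof}
Put $L=H(Y)$ and $B=H(\spn{Y-Y'})$. Projecting from the point $Y'$ shows that $B\geq L-\theta$. So $\Delta=B-L+2\theta+\beta+1$ is at least each of $|B-L|$, $\theta$ and $\beta+1$. It suffices to prove $L=O(\Delta)$. We write $\lesssim$, $\gtrsim$ and $\approx$ for relations that hold up to an additive $O(\Delta)$.

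A {\it homothety} $(\lambda,\tau)$ is a map $y\mapsto\lambda y+\tau$ with ratio $\lambda\neq0$. Call two tuples of points similar if they are equal, or if each has distinct first two entries and a homothety maps one to the other. Fix a representative of every similarity class.

\medskip\noindent{\it Step 1: similarity classes are large.}
Let $Y_0,\ldots,Y_4$ be independent samples, and put $\mathbf Y=(Y_0,\ldots,Y_3)$ and $\delta_{ab}=\spn{Y_a-Y_b}$. Let $R$ and $R^+$ be the representatives of $\mathbf Y$ and $(\mathbf Y,Y_4)$. Write $\mathbf Y=\phi R$ for a homothety $\phi$, taking the identity if $Y_0=Y_1$. Given $R$, the pair $(Y_0,Y_1)$ determines $\phi$. So $H(\phi\mid R)\leq H(Y_0,Y_1\mid\delta_{01})=2L-B\lesssim L$.

Let $U=\delta_{01}+\delta_{02}=\delta_{01}+\delta_{12}$. Projecting $Y_2$ from the affine span of $Y_0,Y_1$ gives $H(\delta_{01},U)\geq B+L-\theta$. By submodularity,
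$$H(\delta_{01},\delta_{02},\delta_{12})\leq H(\delta_{01},\delta_{02})+H(\delta_{01},\delta_{12})-H(\delta_{01},U)\lesssim2L.$$
The directions $\delta_{01},\delta_{0a},\delta_{1a}$ determine the class, unless some triple $Y_0,Y_1,Y_a$ is collinear. That has probability $O(\beta/M)$. Hence $H(R)\lesssim3L$ and $H(R^+)\lesssim4L$, and so
$$H(\phi\mid R)\approx L,\qquad H(\mathbf Y,Y_4\mid R^+)\gtrsim L.$$

\noindent{\it Step 2: a random homothety that nearly preserves $\nu$.}
Let $\phi'$ be a conditionally independent copy of $\phi$ given $R$. Put $\chi=\phi'\phi^{-1}$ and $\mathbf Y'=\chi\mathbf Y$. Then $H(\mathbf Y,\chi)\approx5L$. The pair $(Y_0',Y_1')$ has law $\nu^2$ and direction $\delta_{01}$, and together with $(Y_0,Y_1)$ it determines $\chi$. So $H(Y_0,Y_1,\chi)\leq2L+(2L-B)\lesssim3L$. The same bound holds for $(Y_2,Y_3,\chi)$, because $\Pr[Y_2=Y_3]\leq\beta/M$ and $\chi$ takes at most $2^{4M}$ values. Submodularity gives $H(\chi)\lesssim L$.

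Take $Y=Y_4$, which is independent of $\chi$. Resample $(\mathbf Y,Y)$ within its class, obtaining $\omega(\mathbf Y,Y)$ for a homothety $\omega$ (the identity if $Y_0=Y_1$). Then $\omega\mathbf Y$ and $\mathbf Y'$ are conditionally independent copies of $\mathbf Y$ given $R$, so $\chi\omega^{-1}$ has the law of $\chi$. The point $\chi Y$ is a function of $(\chi\omega^{-1},\omega Y)$ and also of $(\mathbf Y,Y,\chi)$. Together these determine $\omega$. By submodularity,
$$H(\chi Y)\leq H(\chi)+L-H(\omega\mid\mathbf Y,Y,\chi)\lesssim L.$$

\noindent{\it Step 3: a consequence of the hypotheses.}
Let $S$ be a random variable such that $(S,\chi)$ is independent of $Y$. Suppose each value of $S$ confines $\chi$ to a set of one of two kinds:
\begin{itemize}
\item homotheties with a fixed ratio and with $\tau$ in a fixed coset of a subspace $E$, where $\dim E\leq C_0M$;
\item homotheties that map a fixed point $O$ to a fixed point $O'$.
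\end{itemize}
We claim that $H(\chi\mid S)=O(\Delta)$. Given $S$, the point $\chi Y$ determines $Y\bmod E$ in the first case. In the second case it determines $\pi_A(Y)$, where $A$ is the affine span of $O,O'$. Moreover $(Y,\chi Y)$ determines $\chi$, unless $Y=O$. The claim follows from
$$L\gtrsim H(\chi Y\mid S)\geq L-\theta+H(\chi Y\mid Y,S)\gtrsim L+H(\chi\mid S).$$

\noindent{\it Step 4: translations.}
Write $\phi=(\alpha,a)$, $\phi'=(\alpha',a')$ and $\chi=(\lambda,\tau)$, so that $\lambda=\alpha'/\alpha$ and $\tau=a'-\lambda a$. Let $s=H(a\mid R,\alpha)$. Then $H(\lambda)\geq H(\alpha\mid R)\approx L-s$, and so $H(\tau\mid\lambda)\lesssim s$.

Given $S_0=(R,\alpha,\alpha')$, the variables $a'$ and $\lambda a$ are independent, and each takes at most $2^{2M}$ values. Their distance has mean $H(\tau\mid S_0)-s=O(\Delta)$. Apply Theorem~\ref{Th:PFR} for each value of $S_0$. We get subgroups $K$ with $\log|K|=O(M)$ and $H(\tau\bmod K\mid S_0)=O(\Delta)$. For a suitable $C_0$ the $\F$-span of $K$ has dimension at most $C_0M$. Step 3, with $S=(S_0,\tau\bmod K)$, now gives $H(\tau\mid S_0)=O(\Delta)$. Hence $s=O(\Delta)$ and $H(\chi\mid\lambda)=O(\Delta)$.

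\medskip\noindent{\it Step 5: dilations.}
In this step all entropies are conditioned on $R$. We have $H(\chi)\approx L$ and $H(\phi\mid\chi)=2H(\phi)-H(\chi)\approx L$. Let $(\phi_1,\phi_1')=(\phi,\phi')$, and let $(\phi_2,\phi_2')$ be a conditionally independent copy given $(R,\chi)$. Then $I(\phi_1;\phi_2)\leq I(\phi;\chi)=O(\Delta)$, and likewise $I(\phi_1';\phi_2')=O(\Delta)$. Put
$$\psi=\phi_2\phi_1^{-1},\qquad\psi'=\phi_2'(\phi_1')^{-1}=\chi\psi\chi^{-1}.$$
These two homotheties have the same ratio $\sigma$.

Let $\phi_3$ be another copy of $\phi$, independent of everything else given $R$. Then $\psi$ is a function of $(\phi_2\phi_3^{-1},\phi_1\phi_3^{-1})$ and also of $(\phi_1,\phi_2)$. Submodularity gives $H(\psi)\leq2H(\chi)-H(\phi)\lesssim L$, and likewise $H(\psi')\lesssim L$. Further, $H(\sigma)\geq H(\phi_2\mid\chi)-s\gtrsim L$. Therefore $H(\psi,\psi')\leq H(\psi)+H(\psi')-H(\sigma)\lesssim L$. On the other hand $H(\chi,\psi)\geq H(\chi)+H(\phi_2\mid\chi)\gtrsim2L$. We conclude that
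$$H(\chi\mid\psi,\psi')\gtrsim L.$$

If $\sigma\neq1$, then $\psi$ and $\psi'$ have unique fixed points, and $\chi$ maps the first to the second. If $\sigma=1$, then $\phi_1$ and $\phi_2$ have equal ratios, so $\Pr[\sigma=1]\,H(\alpha\mid\sigma=1)\leq I(\phi_1;\phi_2)+1=O(\Delta)$. The same holds for $\alpha'$. Since $H(\chi\mid\lambda)=O(\Delta)$, we get $\Pr[\sigma=1]\,H(\chi\mid\sigma=1)=O(\Delta)$.

Let $S$ consist of $(R,\psi,\psi')$, with $\chi$ appended when $\sigma=1$. Then $H(\chi\mid S)\gtrsim L$, while Step 3 gives $H(\chi\mid S)=O(\Delta)$. Thus $L=O(\Delta)$.
\end{proof}

\section{Random projections}\label{Sec:Proj}

Fix an MR $(2\mu,\mu,\mu)$-configuration. We assume $\mu\geq\ell^C$, where $C$ is a large constant chosen at the end of the proof. All other parameters are bounded by powers of $\ell$ that do not depend on $C$.

Order the groups uniformly at random, and independently order the points of each group uniformly at random. Call the points $y_{s,a}$, with $s\in[2\mu]$ and $0\leq a\leq\mu$. The chords $w_s=y_{s,1}-y_{s,0}$ for $s\in[\mu]$ form a basis of $\F^\mu$. The {\it projection to rank $j$} keeps the first $j$ coordinates in this basis. For a group $s>\mu$, we denote the projections of the chords $y_{s,a}-y_{s,0}$ by $Y_1,Y_2,\ldots$ and call them its {\it vectors}.

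The projected groups $\{0,Y_1,Y_2,\ldots\}$ form an MR configuration in $\F^j$. In particular a proper affine subspace contains at most $j$ points of each. This gives the following.

\begin{itemize}
\item[(G)] Condition on any information about the order of the groups, the orders inside other groups, and at most $\mu/2$ initial points of a given group. Then the next vector of this group lies in any given proper affine subspace with probability at most $2j/\mu$.
\end{itemize}

\subsection{Pinning}

\begin{lemma}\label{Lemma:Pin}
Let $X_1,X_2,\ldots$ be a long enough finite sequence that is exchangeable given $Q$.
\begin{itemize}
\item[(a)] $\sum_{i=0}^{N-1}\TC(X_{is+1},\ldots,X_{is+s}\mid Q,X_{\leq is})\leq sH(X_1\mid Q)$ for all $N$ and $s$.
\item[(b)] If the sequence is exchangeable given $(Q,S)$, then $sI(X_1;S\mid Q)\leq H(S)+\TC(X_1,\ldots,X_s\mid Q)$.
\end{itemize}
\end{lemma}
\begin{proof}
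The numbers $h_i=H(X_{i+1}\mid Q,X_{\leq i})$ do not increase, and the $i$-th term in (a) is at most $s(h_{is}-h_{is+s})$. For (b), subtract $sH(X_1\mid Q,S)\geq H(X_1,\ldots,X_s\mid Q)-H(S)$ from $sH(X_1\mid Q)$.
\end{proof}

Let $Q_j$ consist of the first $m^8$ vectors, in rank $j$, of each of the $N$ groups that follow the first $\mu$. All later groups are called {\it fresh}. We apply Lemma~\ref{Lemma:Pin}(a), summed over $j$, first to groups and then to the vectors of one group. This yields $N\leq m^{15}$ and $t\leq m^7$ such that for all $j\in[J,2J]$:
\begin{itemize}
\item given $Q_j$, the lists of the first $m^8$ vectors of $m$ fresh groups have $\TC\leq m^{-4}$;
\item in a fresh group, $\TC(Y_{t+1},\ldots,Y_{t+m}\mid Q_j,Y_{\leq t})\leq m^{-4}$.
\end{itemize}
The {\it type} $\nu$ of a fresh group is the conditional law of $Y_{t+1}$ given $(Q_j,Y_{\leq t})$. In the {\it product model} we draw $Q_j$, then $m$ independent types from their conditional law given $Q_j$, and then $m$ independent points from each type.

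Put $\varepsilon=J^{-8}/4$, and let $S$ be a random variable with $H(S)\leq J^3$. Pinsker's inequality and Lemma~\ref{Lemma:Pin}(b) give three facts.
\begin{itemize}
\item[(P1)] The product model is within $2/m$ in total variation of the actual law of $Q_j$ and the vectors $Y_{t+1},\ldots,Y_{t+m}$ of $m$ fresh groups.
\item[(P2)] Suppose $S$ is determined by the first $\mu+N$ groups and one fresh group, and $\nu$ is the type of another fresh group. Then $(Q_j,S,\nu)$ is within $\varepsilon$ of the law in which $S$ and $\nu$ are independent given $Q_j$.
\item[(P3)] Suppose $S$ is determined by the points $y_{s,0},\ldots,y_{s,t'}$ of a fresh group $s$ and by at most $2\mu-1$ other groups, where $t\leq t'\leq t+m$. Then $(Q_j,Y_{\leq t},S,Y_{t'+1})$ is within $\varepsilon$ of the law in which the last entry is drawn afresh from $\nu$.
\end{itemize}

Let the {\it list} $\mathcal L$ of a fresh group be the set of points of $\nu$-mass at least $2^{-\ell^3}$. It has at most $2^{\ell^3}$ elements.

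\begin{lemma}\label{Lemma:List}
For every $a>t$ we have $\Pr[Y_a\notin\mathcal L]\leq2J^{-4}$.
\end{lemma}
\begin{proof}
Suppose a type gives mass at least $J^{-4}$ to the complement of its list. With probability at least $\frac12$, $m$ samples from it include $2j^2$ points outside the list. By Lemma~\ref{Lemma:Atoms}, they then include $j$ dependent vectors with probability at least $1/(32j)$. This never happens for the actual vectors. By (P1), such types have probability at most $128j/m\leq J^{-4}$.
\end{proof}

\subsection{The core}

For subspaces $E\subseteq Z\subseteq\F^j$ define the following function of $Q_j$:
$$\Gamma(E,Z)=\E\Big[\max_{E'}\err_\nu(E,E')\ \Big|\ Q_j\Big],$$
where the maximum is over $E\subseteq E'\subseteq Z$ with $\dim E'/E\leq d$. Put $\gamma_j=j/J^5$. Call $Z$ {\it tame} if $\Gamma(E,Z)\geq\gamma_j$ for every proper subspace $E$ of $Z$.

The values $Y\bmod E$ and $Y\bmod E'$ together determine $Y\bmod E\cap E'$. Hence
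\begin{equation}\label{Eqn:Err}
\err_\nu(E\cap E',E')\leq\err_\nu(E,E+E').
\end{equation}
It follows that
\begin{equation}\label{Eqn:Gamma}
\Gamma(E\cap Z,Z)\leq\Gamma(E,Z')\qquad\text{whenever }E,Z\subseteq Z'.
\end{equation}
A proper subspace of a sum fails to contain one of the summands. So by~(\ref{Eqn:Gamma}) a sum of tame subspaces is tame.

\begin{definition}
The core $Z_j$ is the largest tame subspace of $\F^j$. It is a function of $Q_j$.
\end{definition}

The next two lemmas show that the core is small, and that modulo the core no low-dimensional projection loses much information.

\begin{lemma}\label{Lemma:Closed}
$\Gamma(Z_j,\F^j)\leq j\gamma_j$.
\end{lemma}
\begin{proof}
Assume the contrary and write $Z=Z_j$. Let $Z'\supseteq Z$ maximize $\Gamma(Z,Z')-\gamma_j\dim Z'/Z$. The maximum is positive, so $Z'\neq Z$.

Let $Z\subseteq E\subsetneq Z'$. To guess $Y\bmod Z$ from $Y\bmod E'$ we may first guess $Y\bmod E\cap E'$. By~(\ref{Eqn:Err}) this gives $\Gamma(Z,Z')\leq\Gamma(E,Z')+\Gamma(Z,E)$. The choice of $Z'$ then implies $\Gamma(E,Z')\geq\gamma_j$. If instead $E\subsetneq Z'$ does not contain $Z$, the same bound follows from~(\ref{Eqn:Gamma}). So $Z'$ is tame, a contradiction.
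\end{proof}

Call $Q_j$ {\it good} if, conditioned on it, the $m$ groups of $m$ points in the product model form an MR configuration with probability more than $\frac12$. By (P1), $Q_j$ is good with probability at least $1-4/m$.

\begin{lemma}\label{Lemma:Small}
If $Q_j$ is good, then $\dim Z_j\leq D$ and $\E[\max_A\err_\nu(A)\mid Q_j]\leq\gamma_j$. Here $A$ ranges over affine subspaces with $A_0\supseteq Z_j$ and $\dim A_0/Z_j\leq1$.
\end{lemma}
\begin{proof}
Fix a good $Q_j$ for which one of the assertions fails. Write $Z=Z_j$ and $\gamma=\gamma_j$. We scan the groups of the product model, revealing the type $\nu$ and the first point $y$ of each, and build a chain $E_0\subsetneq\dots\subsetneq E_{n_0}$ as in Lemma~\ref{Lemma:Moves}. Let $E$ be the current subspace, so that $\dim E\leq D$. The construction keeps $E$ inside $Z$ until it equals $Z$, so there are two cases.

\begin{itemize}
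\item $E\subsetneq Z$. Since $Z$ is tame, with probability at least $\gamma/2$ the next type has $\err_\nu(E,E')\geq\gamma/2$ for some $E\subseteq E'\subseteq Z$ with $\dim E'/E\leq d$. We then use this group. Draw $Y$ from $\nu$, and draw $Y'$ from $\nu$ conditioned on $Y'\equiv Y\bmod E'$. Put $\kappa=Y'-Y$.

\item $E\supseteq Z$. Then $\dim Z\leq D$, so it is the second assertion that fails. By (G), with probability at least $\gamma/4$ the next group has an admissible $A=O+A_0$ with $\err_\nu(A)\geq\gamma/2$ and $y\notin A+E$. We then use this group. Draw $Y$ from $\nu$, and draw $Y'$ from $\nu$ conditioned on $\pi_A(Y')=\pi_A(Y)$. Choose $c\neq0$ with $c(Y'-O)\equiv Y-O\bmod A_0$, and put
$$\kappa=c(Y'-y)-(Y-y)\equiv(c-1)(O-y)\mod A_0.$$
Then $\kappa$ lies in $E'=E+A_0+\spn{O-y}$. If $Y'\not\equiv Y\bmod A_0$, then $c\neq1$ and so $\kappa\notin E$.
\end{itemize}
In both cases $Y'$ has law $\nu$ and $\dim E'/E\leq d$. Also $\Pr[\kappa\notin E]\geq\gamma/2$, because $Y'$ is a randomized guess for $Y$. Put $u=Y-y$. Then $u+\kappa$ is a nonzero multiple of $Y'-y$.

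As the next member of the chain take a minimal subspace $E^+$ with $E\subsetneq E^+\subseteq E'$ and $\Pr[\kappa\in E^+\setminus E]\geq\frac\gamma{2d}\dim E^+/E$. By minimality, $\Pr[\kappa\in E^+\setminus E'']\geq\gamma/(2d)\geq J^{-5}$ whenever $E\subseteq E''\subsetneq E^+$. Together with (G), this verifies the hypotheses of Lemma~\ref{Lemma:Moves}. Since $m$ is much larger than $n_0/\gamma$, the chain is completed with probability at least $0.9$.

At each of the remaining $m-1$ positions of each group, draw an independent pair $(Y,Y')$. In a used group it is distributed as above. In an unused group $Y'=Y$ has law $\nu$. A vector of bits, one per position, selects $Y$ or $Y'$ at every position. Let $\mathcal F$ be the family of bit vectors that select an MR configuration.

Each fixed bit vector selects a sample of the product model. So $\mathcal F$ has expected density more than $\frac12$. By Lemma~\ref{Lemma:Pajor}, a uniformly random set $\mathcal I$ of positions is shattered with probability more than $\frac12$.

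However, with probability at least $0.9^3>\frac12$ the chain is completed, $\mathcal I$ contains $J^8$ positions of each used group, and Lemma~\ref{Lemma:Moves} succeeds on these positions. It gives a pattern on a subset of $\mathcal I$ that makes $j$ chords to the first points dependent. No member of $\mathcal F$ extends this pattern, so $\mathcal I$ is not shattered. This is a contradiction.
\end{proof}

We now show that for some $j$ the core is compatible with projection. Let $e=Y_1$ be the first vector of a fresh group in rank $j$. Swap this group with group $j$ in the ordering. The new ordering is again uniform. For all other groups, its rank $j-1$ vectors are the images of the old rank $j$ vectors under the projection $\pi:\F^j\to\F^{j-1}$ along $e$. Let $Z'$ be the rank $j-1$ core of the new ordering.

\begin{proposition}\label{Prop:Core}
There is $j\in(J,2J]$ such that, with probability $1-O(D/J)$, we have $e\notin Z_j$ and $Z'=\pi Z_j$.
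\end{proposition}
\begin{proof}
Fix any $j$ in this range and write $Z=Z_j$. We write $\nu'$ and $\Gamma'$ for the type and the function $\Gamma$ in rank $j-1$ of the new ordering. Let $\mathcal B$ be the event that $e\notin Z$ but $\pi Z$ is not tame. On $\mathcal B$ choose $E\subsetneq Z$ with $\Gamma'(\pi E,\pi Z)<\gamma_{j-1}$. For another fresh group, let $E'$ attain the maximum of $\err_\nu(E,E')$ in the definition of $\Gamma(E,Z)$. We use (P2) with $S=(1_{\mathcal B},e,Z,E)$, and (P3) with $E'$ added to $S$.

Consider the following rule for guessing $Y\bmod E$ from $Y\bmod E'$. Compute $\pi Y\bmod\pi E'$, and guess $\pi Y\bmod\pi E$ by the rule that is optimal for $\nu'$. If this guess is right we recover $Y\bmod E$, because $E'\cap(E+\spn e)=E$. Apply this rule to $Y=Y_{t+1}$. Using (P2) and (P3) in rank $j$, and then (P3) and (P2) in rank $j-1$, we get
\begin{align*}
\gamma_j\Pr[\mathcal B]&\leq\E[1_{\mathcal B}\,\err_\nu(E,E')]+\varepsilon\leq\Pr[\mathcal B\text{ and the rule errs}]+2\varepsilon\\
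&\leq\E[1_{\mathcal B}\,\err_{\nu'}(\pi E,\pi E')]+3\varepsilon\leq\gamma_{j-1}\Pr[\mathcal B]+4\varepsilon.
\end{align*}
Hence $\Pr[\mathcal B]\leq J^{-3}$.

By Lemma~\ref{Lemma:Small} and (G), outside an event of probability $2J^{-3}$ we therefore have $e\notin Z$ and $Z'\supseteq\pi Z$. Let $f_j$ be the probability that the conclusion of the proposition fails for $j$. Then
$$\E\dim Z_{j-1}-\E\dim Z_j\geq f_j-O(J^{-2}).$$
Sum over $j\in(J,2J]$ and use $\E\dim Z_J\leq D+1$. Some $f_j$ is $O(D/J)$.
\end{proof}

\section{The lower bound}\label{Sec:Lower}

Fix $j$ as in Proposition~\ref{Prop:Core}, and write $Q=Q_j$ and $Z=Z_j$. A bar denotes reduction modulo $Z$. Put $T=m^8$. The {\it window} $W_g$ consists of $\bar Y_1,\ldots,\bar Y_T$ for each of $g$ fresh groups, where $gT\leq\mu/4$. Let
$$\mathcal E_g=H(W_g\mid Q).$$

Take one more fresh group. By Lemma~\ref{Lemma:Pin}(a) with $s=2$, there is $t'\in[t,t+m]$ such that
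\begin{equation}\label{Eqn:Pair}
I(Y_{t'+1};Y_{t'+2}\mid\mathcal H)\leq J^{-4},\qquad\text{where }\mathcal H=(Q,W_g,Y_{\leq t'}).
\end{equation}
The entropies of a new point and of a new direction are
$$L_g=H(\bar Y_{t'+1}\mid\mathcal H),\qquad B_g=H(\spn{\bar Y_{t'+2}-\bar Y_{t'+1}}\mid\mathcal H).$$
The first $t'$ vectors have entropy at most $t'j\ell\leq T$. So the chain rule gives
\begin{equation}\label{Eqn:Increment}
\mathcal E_{g+1}-\mathcal E_g\leq T(L_g+1).
\end{equation}
When $Q$ is good we have $\dim Z\leq D$, and by (G) each direction has conditional probability at most $2j/\mu$. Hence
\begin{equation}\label{Eqn:Base}
B_g\geq\tfrac12\log\mu.
\end{equation}

\begin{lemma}\label{Lemma:Expand}
$B_g\geq(1+c_0)L_g-O(1)$.
\end{lemma}
\begin{proof}
Let $\nu^*$ be the law of $Y=Y_{t'+1}$ given $\mathcal H$, and let $\delta=\nu^*(\F^j\setminus\mathcal L)$. By Lemma~\ref{Lemma:List}, $\E\delta\leq2J^{-4}$.

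Consider the following projections of $\F^j/Z$: quotients by subspaces of dimension at most $d$, and projections from affine subspaces of dimension at most one. Let $\eta$ be the maximum, over these projections, of the least error under $\nu^*$ in guessing $\bar Y$ from its projection.

To bound $\eta$, take the maximizing projection as $S$ in (P3), and guess by the rule that is optimal for the type $\nu$. For a projection from $A$, first guess $Y\bmod A_0$ and then $Y\bmod Z$. Lemmas~\ref{Lemma:Closed} and~\ref{Lemma:Small} give
$$\E\eta\leq2j\gamma_j+\gamma_j+4/m+\varepsilon=O(J^{-3}).$$

Modify $\nu^*$ by moving all mass outside $\mathcal L$ to zero, and reduce modulo $Z$. When $Q$ is good, the result satisfies the hypotheses of Proposition~\ref{Prop:Directions} with
$$M=\ell^3+1,\qquad\theta=1+(\eta+\delta)M,\qquad\beta=(2j/\mu+\delta)M.$$
Here we used Fano's inequality, (G), and $C_0M\leq d$. Both $\theta$ and $\beta$ have mean $O(1)$.

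Average the conclusion of the proposition over $\mathcal H$. It remains to undo the modification, to replace two independent samples by the actual pair using~(\ref{Eqn:Pair}), and to include the values of $Q$ that are not good. Each of these steps involves probability $O(J^{-2})$, so it changes the entropies by $O(1+j\ell J^{-2})=O(1)$.
\end{proof}

\begin{lemma}\label{Lemma:Window}
If $K=gT\geq m^{25}$, then $B_g\leq\mathcal E_g/K+\log K+O(1)$.
\end{lemma}
\begin{proof}
Let $v_1,\ldots,v_K\in\F^\mu$ be the chords whose images form the window. Let $U\subseteq\F^\mu$ be the preimage of the core $Z_{j-1}$, and let $j'$ be its codimension.

For each $i$ with $j\leq i\leq K$ we define an {\it $i$-th model}. Put a spare fresh group in position $j$, move the old group $j$ to position $i$ if $i>j$, and make the old group $i$ fresh. This is a fixed relabeling, so the ordering stays uniform. In the $i$-th model the projection to rank $j$ kills the chords $w_s$ with $s\geq j$ and $s\neq i$. Projecting further along $w_i$ gives the original projection to rank $j-1$.

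Let $U_i\subseteq\F^\mu$ be the preimage of the rank $j$ core of the $i$-th model. Reorder the points of the old group $i$ so that $w_i$ becomes the chord between its points $t'+1$ and $t'+2$. Let $\mathcal H_i$ be the variable $\mathcal H$ for this model and this group. Then $X_i=\spn{w_i\bmod U_i}$ satisfies $H(X_i\mid\mathcal H_i)=B_g$.

Call $i$ {\it regular} if $U=U_i\oplus\spn{w_i}$ and $v_1,\ldots,v_{j'}$ is a basis modulo $U$. By Proposition~\ref{Prop:Core} and (G), each $i$ is regular with probability $1-O(D/J)$.

\medskip\noindent{\it The point.}
If the index $j$ is regular, let $P$ be the $j\times K$ matrix whose columns are the coordinates of $v_1,\ldots,v_K$ modulo $U$ in the basis $v_1,\ldots,v_{j'}$, padded with zeros. Otherwise let $P=0$. Identify $\F^j$ with the extension $\mathbb L$ of $\F$ of degree $j$, so that $P\in\mathbb L^K$. The point $P$ is determined by one bit together with $Q$, $W_g$ and the projection of $w_j$, all taken in the $j$-th model. Since $H(Q)\leq m^{24}$, we get
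$$H(P)\leq\mathcal E_g+K.$$

\noindent{\it The lines.}
Let $G_i$ be the event that both $i$ and $j$ are regular. On $G_i$, let $v$ be the first window chord that completes $v_1,\ldots,v_{j'}$ to a basis modulo $U_i$. Let $\rho_i$ be the last coordinate functional of this basis, and put $\vec\rho_i=(\rho_i(v_1),\ldots,\rho_i(v_K))\in\F^K$. Let $M_i\in\mathbb L^K$ hold the other $j'$ coordinates of $v_1,\ldots,v_K$, padded with zeros.

Since $v_1,\ldots,v_{j'}$ is a basis modulo $U$, we have $\rho_i(w_i)\neq0$. So $w_i$ is proportional to $v+\sum_{a\leq j'}\xi_av_a$ modulo $U_i$. Viewing $\xi$ as an element of $\mathbb L$, we obtain
$$P=M_i-\xi\vec\rho_i.$$
Thus $P$ lies on the line $\Lambda_i=M_i+\mathbb L\vec\rho_i$. On $G_i$ this line is determined by $\mathcal H_i$, and $(P,\mathcal H_i)$ determines $X_i$.

The directions of these lines are linearly independent. Indeed, suppose $\sum c_i\rho_i$ vanishes on $v_1,\ldots,v_K$, with $c_i\in\F$. It also vanishes on $w_{K+1},\ldots,w_\mu$. Together these $\mu$ chords form a basis, so the functional is zero. Evaluating it at $w_i$ gives $c_i=0$, because $\rho_{i'}(w_i)=0$ for $i'\neq i$. Independence over $\F$ implies independence over $\mathbb L$. Define the remaining $\Lambda_i$, $i\in[K]$, arbitrarily so as to have $K$ lines through $P$ with independent directions.

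\medskip\noindent{\it The entropies.}
For $j\leq i\leq K$,
$$H(P\mid\Lambda_i)\geq\Pr[G_i]\,H(X_i\mid\mathcal H_i,G_i)\geq B_g-1-\Pr[\neg G_i]\,H(X_i\mid\mathcal H_i,\neg G_i).$$
By Lemma~\ref{Lemma:List}, except with probability $4J^{-4}$ the direction $X_i$ is one of $2^{2\ell^3}$ values determined by $\mathcal H_i$. So the last term is $O(1+\ell^3D/J+j\ell J^{-4})=O(1)$. Theorem~\ref{Th:Joints} now gives
$$(K-j+1)(B_g-O(1))\leq\mathcal E_g+K+K\log K.$$
The lemma follows, since $jB_g\leq j^2\ell\leq K$.
\end{proof}

\begin{theorem}\label{Th:Main}
For every prime $p$ there is $c>0$ such that the following holds. If an MR local or data-local $(k,r,h)$-code exists over a field $\F_q$ of characteristic $p$, then
$$\log q\geq c\cdot\min\{r,h,k/r\}^c.$$
\end{theorem}
\begin{proof}
We may assume $h\geq2$. Deleting the local parities leaves an MDS code, so $q>k$, as observed in~\cite{GHJY}. By decreasing $c$ we may therefore assume that $\ell$ is large. By Lemma~\ref{Lemma:Config}, it suffices to derive a contradiction from $\mu\geq\ell^C$ for a large constant $C$.

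Put $g_1=m^{17}$ and $g_2=g_1\lceil(2J\ell)^{8/c_0}\rceil$. For $g_1\leq g\leq g_2$ let $x_g=\mathcal E_g/(gT)$, and note that $x_g\leq2J\ell$. By Lemmas~\ref{Lemma:Expand} and~\ref{Lemma:Window}, there is a number $\zeta\geq1$ with $\zeta=O(\log\ell)$, independent of $C$, such that
$$B_g\leq x_g+\zeta\qquad\text{and}\qquad(1+c_0)(L_g+1)\leq B_g+\zeta.$$
Choose $C$ so large that $\log\mu\geq20\zeta/c_0$. Then~(\ref{Eqn:Base}) gives $x_g\geq9\zeta/c_0>1$. Consequently
$$L_g+1\leq\frac{x_g+2\zeta}{1+c_0}\leq\left(1-\frac{c_0}4\right)x_g.$$
By~(\ref{Eqn:Increment}) we get $x_{g+1}\leq\big(1-\frac{c_0}{4(g+1)}\big)x_g$. Multiplying these inequalities,
$$x_{g_2}\leq2J\ell\left(\frac{g_1+1}{g_2+1}\right)^{c_0/4}<1.$$
This contradicts $x_{g_2}>1$.
\end{proof}

\section{Asymptotic parameters}\label{Sec:Asymp}

Theorem~\ref{Th:Main} shows that in fixed characteristic an alphabet of polynomial, or even quasi-polynomial, size is possible only if one of $r$, $h$ and $k/r$ is at most $(\log k)^{O(1)}$. If all three are $k^{\Omega(1)}$, the alphabet has size $2^{k^{\Omega(1)}}$. The same bounds hold with several local parities per group: delete all but one of them and rescale the coordinates.

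Together with the known constructions, this determines the symbol length up to a polynomial.

\begin{corollary}
Suppose $r\mid(k+h)$, $2\leq h\leq k$ and $\min\{r,h\}\leq k/r$. Let $q$ be the size of the smallest field of characteristic two over which an MR local $(k,r,h)$-code exists. Then
$$\log q=\big(\min\{r,h\}\cdot\log k\big)^{\Theta(1)}.$$
\end{corollary}
\begin{proof}
The construction of~\cite{GG} gives $\log q=O(\min\{r,h\}\log k)$. For the lower bound, take the geometric mean of the bound of Theorem~\ref{Th:Main} and the bound $\log q>\log k$.
\end{proof}

\section{Open questions}\label{Sec:Open}

We have shown that the symbols of an MR code with locality must be polynomially long in $\min\{r,h,k/r\}$. Several problems remain.
\begin{enumerate}
\item The first question of~\cite{GHJY}, whether fields of size $O(k)$ suffice for constant $r$ and $h$, is not settled here. Our argument needs $h$ to be at least a power of $\log q$.
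\item Is $\log q=\Omega(\min\{r,h\})$ when there are enough groups? The exponent in our proof is far from this.
\item Does a similar bound hold for a constant number of groups, for instance two? Lemma~\ref{Lemma:Small} and Lemma~\ref{Lemma:Window} both use many groups.
\item Can the exponent be made independent of the characteristic? Only Step 4 of Proposition~\ref{Prop:Directions} would have to change.
\end{enumerate}

\end{document}
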